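# Mahler measures of elliptic curves of rank one

Claude

*Autonomous unpublished manuscript*

This note establishes the formulas

$$m(y^2+3xy+y-x^3-x^2)=-\tfrac32\,L'(E_{61},0),\tag{1}$$

$$m(y^2-3xy+y-x^3+x^2)=-L'(E_{79},0),\tag{2}$$

$$m\big((x-1)(x^2+1)y^2+(8x^3+15x^2-x+2)y-(x^2+1)^2\big)=-\tfrac{25}4\,L'(E_{43},0).\tag{3}$$

Here $m(P)$ is the mean of $\log|P|$ on the torus $|x|=|y|=1$, and $E_p$ is the elliptic curve $X_0^+(p)=X_0(p)/w_p$. Each polynomial is a plane model of the corresponding curve.

These are cases of Boyd's conjecture [Bo], which grew out of Deninger's work [De]. It concerns genus one polynomials that do not vanish on the torus and are *tempered*, meaning that their edge polynomials are cyclotomic. Beilinson [Be] produced an element of $K_2(E)$ whose regulator is a rational multiple of $L'(E,0)$. Since the rank of $K_2(E)$ is unknown, a proof of Boyd's conjecture has to compare this element with $\{x,y\}$.

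The comparisons known to us rest on complex multiplication [RV1] or on modular units [Br1], [Me], [RZ], [Zu], [Br2]; see [Br3] for the limits of the second method and [Ro] for a recent account. Neither applies to $E_p$. It has rank one and no complex multiplication, and all the cusps map to its origin. For $E_{37}$, Rodriguez-Villegas [RV2] found the ratio of two Mahler measures and left their values open. Our method also gives these:

$$\begin{aligned}m(y^2+4xy+y-x^3+x^2)&=-\tfrac72\,L'(E_{37},0),\\ m(y^2+2xy+y-x^3-2x^2-x)&=-\tfrac52\,L'(E_{37},0).\end{aligned}\tag{4}$$

All these formulas come from one result, valid for infinitely many levels, in which Heegner points take the place of cusps. Let $N>11$ fall under one of the following cases, as every $N>11$ prime to $7$ does. The divisors $T_n$ are defined in §1.

| case | $\ell$ | $N \bmod \ell$ | $T$ | $T'$ | $t_0$ | $\kappa$ |
|---|---|---|---|---|---|---|
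| I | 5 | 2, 3 | $T_2$ | $T_3$ | 2 | 25 |
| II | 7 | 3, 5, 6 | $T_3$ | $T_5$ | 3 | 7 |
| III | 7 | 1, 2, 4 | $T_2-T_1$ | $T_{11}-4T_2$ | 2 | 7 |

Put $\eta(u,v)=\log|u|\,d\arg v-\log|v|\,d\arg u$.

**Theorem.** *There are meromorphic functions $\psi,\psi'$ on the upper half plane $\mathbb H$, with powers that are rational functions on $X_0^+(N)$ and with the Heegner divisors described in (8), having the following property. Let $f$ be a newform of weight $2$ on $\Gamma_0(N)$ such that $\omega_f=2\pi i f(z)\,dz$ is fixed by $w_N$. Then*

$$\int_{X_0^+(N)}\eta(\psi,\psi')\wedge\omega_f=\frac{\kappa\pi}{6}\,L'(f,0)\;\operatorname{Re}\int_{i\infty}^{a/\ell}\omega_f,\qquad Na^2\equiv t_0 \pmod \ell.\tag{5}$$

We do not prove Boyd's conjecture in general. The step from (5) to a given polynomial is carried out one curve at a time.

## 1. Two functions on $X(\ell)\times X(\ell)$

Write $X=X(\ell)$, $Y=Y(\ell)$, $G=PSL_2(\mathbb F_\ell)$ and $\nu=\operatorname{diag}(N,1)$. Let $g\in G$ act on $X\times X$ as $(g,\nu g\nu^{-1})$. The involution $\tau(z,w)=(-1/w,-1/z)$ normalizes this action, and we write $G^+$ for the finite group they generate. The map $z\mapsto(z,Nz)$ intertwines $\Gamma_0(N)$ with $G$ and $w_N$ with $\tau$.

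Let $n$ be $1$ or a prime, with $nN$ a nonzero square modulo $\ell$. Let $\mathcal M_n$ be the set of integer matrices of determinant $n$ that are congruent modulo $\ell$ to a multiple of $\nu$. The graphs $w=Mz$, for $M\in\mathcal M_n$, define a curve $T_n\subset X\times X$. These are the Hirzebruch–Zagier curves [HZ] of the surfaces studied in [KS].

Both projections of $T_n$ have degree $\deg T_n=\sigma_1(n)$. The curve is stable under $G^+$, since $\tau$ transposes $M$. Any two elements of $\mathcal M_n$ are related by $M'=\gamma_2M\gamma_1^{-1}$ with $\gamma_i\in SL_2(\mathbb Z)$, and then $\gamma_2\equiv\pm\nu\gamma_1\nu^{-1}$ automatically. So $T_n/G$ has normalization $X_0(n)$, on which $\tau$ acts as $w_n$. In particular, *$T_n/G^+$ has only one cusp.*

**The correspondences $T$ and $T'$ kill $S_2(\Gamma(\ell))$.** For $\ell=5$ this space is zero. For $\ell=7$ it is an irreducible representation $V$ of $G$ of dimension $3$, and $T_n$ intertwines $V$ with its twist by $\nu$. In case II the twist is not isomorphic to $V$, so $T_n$ acts as $0$.

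In case III, Schur's lemma shows that $T_n$ acts as a multiple of the isomorphism $T_1$. To find the multiple, apply $T_n$ to $g(z/7)$, where
$$g=q+q^2-q^4-3q^8-3q^9+4q^{11}+\cdots$$
is the newform of level $49$. The matrices in $\mathcal M_n$ are diagonal modulo $7$, so on this form $T_n$ is the usual Hecke operator. Thus $T_2$ acts as $T_1$ and $T_{11}$ acts as $4T_1$, which proves the claim.

It follows that $T$ is linearly equivalent to $D_1\times X+X\times D_2$ for unique classes $D_1,D_2$, which are therefore $G$-invariant. The space $(\operatorname{Pic}X\otimes\mathbb Q)^G$ is spanned by the sum of the cusps. Hence there is a meromorphic function $\Psi$ on $\mathbb H^2$ with divisor $T$, such that some power $\Psi^k$ is a rational function on $X\times X$ with $G^+$-invariant divisor. After enlarging $k$, the function $\Psi^k$ is itself invariant. Define $\Psi'$ from $T'$ in the same way, and set
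$$\psi(z)=\Psi(z,Nz),\qquad \psi'(z)=\Psi'(z,Nz).$$

**The tame symbols are constant.** Suppose that the graphs of $M\in\mathcal M_n$ and $M'\in\mathcal M_{n'}$ meet in $\mathbb H^2$, with $n\ne n'$. Then $A=n'M'^{-1}M$ is elliptic and is scalar modulo $\ell$. So
$$(\operatorname{tr}A)^2-4nn'=\ell^2D$$
for a discriminant $D\le-3$, which forces $4nn'\ge3\ell^2$. This inequality fails for every pair in the table. In each case, therefore, the curves $T_n$ that occur are pairwise disjoint in $Y\times Y$.

The tame symbol of $\{\Psi^k,\Psi'^k\}$ along $T_n$ is then a function on $T_n/G^+$ with no zero or pole outside the single cusp. So it is constant. This has two consequences.

First, *$\Psi^k$ is constant on $T_3$, $T_5$, $T_{11}$ in cases I, II, III respectively.*

Second, the form
$$\Omega=d\log\Psi\wedge d\log\Psi'$$
has no residue along any $T_n$. It is holomorphic on $Y\times Y$ with at most simple poles along the boundary, so it lies in $M_2(\Gamma(\ell))\otimes M_2(\Gamma(\ell))$.

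**The constant terms of $\Omega$.** Label the cusp $\gamma^{-1}\infty$ of $X$ by the bottom row of $\gamma$, a nonzero vector $v\in\mathbb F_\ell^2/\pm1$. Near a pair of cusps $(v,v')$ let $q_1,q_2$ be the corresponding variables, so that $q_1^{1/\ell},q_2^{1/\ell}$ are local coordinates.

The curve $T_n$ can pass through $(v,v')$ only if $v'=\lambda v\nu^{-1}$ for a scalar $\lambda$. Using $G$ we may then take $v=(0,1)$. The branches through this point come from the matrices $\left(\begin{smallmatrix}a&\ell b\\0&d\end{smallmatrix}\right)$ with $ad=n$ and $a\equiv td$, where $t=N\lambda^{-2}$. Together they have the equation
$$\prod_{ad=n,\ a\equiv td}\big(q_2^{d/\ell}-q_1^{a/\ell}\big)=0.$$

Up to a unit, $\Psi$ is $(q_1q_2)^\rho$ times the local equation of $T$. Counting zeros and poles on a fibre gives $\rho=-\deg T/|G|$. Put
$$e_{T_n}(t)=\sum_{ad=n,\ a\equiv td}a$$
and extend this linearly. The leading monomial of $\Psi$, as $q_2\to0$ and then $q_1\to0$, is $q_1^{\rho+e_T(t)/\ell}q_2^{\rho}$. So the constant term of $\Omega$ at $(v,\lambda v\nu^{-1})$ is $(2\pi i)^2c(N\lambda^{-2})\,dz\wedge dw$, where

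$$c(t)=\frac{e_{T'}(t)\deg T-e_T(t)\deg T'}{\ell\,|G|}.\tag{6}$$

At all other pairs of cusps the constant term is $0$. The data entering (6) are as follows.

| case | $t$ | $e_T(t)$ | $e_{T'}(t)$ | $\deg T,\ \deg T'$ |
|---|---|---|---|---|
| I | $2,3$ | $2,1$ | $1,3$ | $3,\ 4$ |
| II | $3,5,6$ | $3,1,0$ | $1,5,0$ | $4,\ 6$ |
| III | $1,2,4$ | $-1,2,1$ | $0,-7,7$ | $2,\ 0$ |

Since $|G|=60$ or $168$, in every case

$$c(t_0)=-\frac1{12\ell},\qquad c(t_0^{-1})=\frac1{12\ell},\qquad c(t)=0\ \text{ otherwise}.\tag{7}$$

**The divisors of $\psi$ and $\psi'$.** The graph of $M\in\mathcal M_n$ meets $w=Nz$ at the fixed point of $A=nM^{-1}\nu$, and it does so transversally. The matrices $A$ that arise are exactly the integer matrices of determinant $nN$ that are scalar modulo $\ell$ and have first column divisible by $N$. Write
$$A=\begin{pmatrix}(r-\ell b)/2&-\ell c\\ \ell a&(r+\ell b)/2\end{pmatrix}.$$
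Then $T_n$ contributes a simple zero at the root in $\mathbb H$ of $az^2+bz+c$ for each solution in integers of

$$b^2-4ac=\frac{r^2-4nN}{\ell^2}<0,\qquad a>0,\quad N\mid a,\quad \ell b\equiv r \pmod{2N}.\tag{8}$$

For fixed $r$ these roots form a Heegner divisor in the sense of [GKZ], and $w_N$ exchanges $r$ and $-r$.

## 2. The regulator of $\{\psi,\psi'\}$

We compare $\eta(\Psi,\Psi')$ with a form built from Eisenstein series. Let
$$\mathcal E_v(z,s)=\sum \frac{(\operatorname{Im}z)^s}{|cz+d|^{2s}},$$
summed over coprime pairs $\pm(c,d)\equiv v$. Let $h_v$ be the value at $s=1$ of $-2\pi(\mathcal E_v-\mathcal E_*)$, where $\mathcal E_*$ is the mean of the $\mathcal E_v$. This is a real harmonic function on $Y$. The form $2\partial h_v$ has constant term $2\pi i\,(\delta_{v,v'}-\ell/|G|)\,dz$ at the cusp $v'$.

With $d^c=-i(\partial-\bar\partial)$, put
$$\eta_0=\sum_{v,\lambda}c(N\lambda^{-2})\Big(h_v(z)\,d^ch_{\lambda v\nu^{-1}}(w)-h_{\lambda v\nu^{-1}}(w)\,d^ch_v(z)\Big),$$
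where $\lambda$ runs over $\mathbb F_\ell^*/\pm1$. This form is $G$-invariant. We have $d\eta_0=\operatorname{Im}\Omega_0$, where $\Omega_0$ is the corresponding sum of the forms $2\partial h_v\wedge2\partial h_{\lambda v\nu^{-1}}$. Since $\sum_tc(t)=0$, the forms $\Omega_0$ and $\Omega$ have the same constant terms.

Let $U$ be the complement in $Y\times Y$ of the supports of $T$ and $T'$, and put $\theta=\eta(\Psi,\Psi')-\eta_0$. The form $\Omega-\Omega_0$ lies in $S_2\otimes M_2+M_2\otimes S_2$, so its class in $H^2(U,\mathbb C)$ lies in $F^2\cap W_3$. The class is real, because $\operatorname{Im}(\Omega-\Omega_0)=d\theta$. As $F^2\cap\bar F^2\cap W_3=0$, the class vanishes. A holomorphic logarithmic form with zero class is zero [Del]. Hence $\Omega=\Omega_0$ and $\theta$ is closed.

The residues of $\theta$ give a real combination of the $T_n$ whose class in $H^2(Y\times Y)$ is zero. Every such combination lies in the span of $T$ and $T'$. This is clear in cases I and II. In case III it holds because $T_1$ acts nontrivially on $H^1(X)$.

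We may therefore remove all the residues by multiplying $\Psi$ and $\Psi'$ by constants. This does not affect (5), since $\int d\arg\psi\wedge\omega_f=0$ and likewise for $\psi'$. The class of $\theta$ now comes from $H^1(Y\times Y,\mathbb R)^G$, which is zero because $Y/G$ is the affine line.

Thus $\theta$ is the differential of a $G$-invariant function. On $X_0(N)$ this function grows at most like $\log^2$ at finitely many points, and Stokes' theorem gives

$$J:=\int_{X_0(N)}\eta(\psi,\psi')\wedge\omega_f=\int_{X_0(N)}\eta_0\wedge\omega_f.\tag{9}$$

We evaluate the right side by the Rankin–Selberg method, as Beilinson did [Be] (see also [Br1]). For a nontrivial even character $\chi$ modulo $\ell$, put $\mathcal E_\chi=\sum_{a\in\mathbb F_\ell^*/\pm1}\chi(a)\,\mathcal E_{(0,a)}$. At $s=1$ we have $-4\pi\,\partial\mathcal E_\chi=2\pi iF_\chi\,dz$, where
$$F_\chi=1+\frac2{L(-1,\bar\chi)}\sum_{n\ge1}\sum_{d\mid n}\bar\chi(d)\,d\,q^n.$$

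The group $\Gamma_0(N)$ permutes the lines of $\mathbb F_\ell^2$ transitively, and the stabilizer of $(0,*)$ is $\Gamma_0(N\ell)$. For harmonic $h,h'$ with logarithmic singularities, Stokes' theorem gives
$$\int(h\,d^ch'-h'\,d^ch)\wedge\omega_f=-2i\int h'\,\bar\partial h\wedge\omega_f.$$
Expanding in characters, and noting that the trivial character has coefficient zero, we get

$$J=-\frac{32\pi^3}{\ell-1}\sum_{\chi\ne1}\sum_\lambda c(N\lambda^{-2})\,\bar\chi(\lambda)\,I_\chi(1),\qquad I_\chi(s)=\int_{X_0(N\ell)}\mathcal E_\chi(Nz,s)\,f\,\overline{F_\chi}\,dx\,dy.\tag{10}$$

Now
$$L(2s,\chi)\,\mathcal E_\chi(Nz,s)=\frac{N^s}2\sum_{N\ell\mid c}\frac{\chi(d)\,y^s}{|cz+d|^{2s}}.$$
By Möbius inversion, restricting this sum to $d$ prime to $N$ changes it by series of level $\ell N/e$, where $e\mid N$ and $e>1$. These contribute nothing to $I_\chi$, because $f$ is new. The restricted sum unfolds.

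Let $L^{(N)}$ denote the $L$-function without its Euler factors at the primes dividing $N$. With $f=\sum a_nq^n$ we have
$$\sum_na_n\sum_{d\mid n}\chi(d)\,d\;n^{-s-1}=\frac{L(f,s+1)L(f,\chi,s)}{L^{(N)}(2s,\chi)}.$$
Therefore
$$I_\chi(s)=\frac{2N^s\,\Gamma(s+1)}{(4\pi)^{s+1}}\cdot\frac{L(f,s+1)L(f,\chi,s)}{L(2s,\chi)L(-1,\chi)}.$$

Write $\{r\}=\int_{i\infty}^r\omega_f$, and let $\mathfrak g(\chi)$ be the Gauss sum. We use the standard identities
$$L(2,\chi)=-\frac{2\pi^2\mathfrak g(\chi)}{\ell^2}L(-1,\bar\chi),\qquad \mathfrak g(\bar\chi)L(f,\chi,1)=\sum_{a\in\mathbb F_\ell^*}\bar\chi(a)\{a/\ell\}.$$
We also use $NL(f,2)=-4\pi^2L'(f,0)$, which is the functional equation of $f$. Finally, $|L(-1,\chi)|^2=4/\kappa$ for all the characters involved. Substituting in (10) gives

$$J=-\kappa\pi\ell\;L'(f,0)\sum_{a\in\mathbb F_\ell^*}c(Na^2)\,\{a/\ell\}.\tag{11}$$

Suppose $Naa'\equiv-1\pmod\ell$. Applying $w_N$ and then $\left(\begin{smallmatrix}*&a'\\Na&\ell\end{smallmatrix}\right)\in\Gamma_0(N)$ shows that $\{a'/\ell\}=-\{a/\ell\}$, and here $Na'^2\equiv(Na^2)^{-1}$. Also $\{-r\}=\overline{\{r\}}$. By (7), the sum in (11) is $-\operatorname{Re}\{a/\ell\}/(3\ell)$, where $Na^2\equiv t_0$. The integral over $X_0^+(N)$ is $J/2$, so (5) is proved.

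## 3. Relations in $K_2(E)$

From now on $N=p$ and $E=X_0^+(p)$ is one of the curves below, with the cusp as origin. We take the following facts from the tables [Cr], [LM]. The equations are minimal, and $\omega_f$ is a Néron differential. The group $E(\mathbb Q)$ is infinite cyclic, generated by $P=(0,0)$. Its integral points are the $\pm nP$ with $n$ as listed.

| $p$ | equation | $n$ | $a_2,a_3,a_5,a_7$ |
|---|---|---|---|
| 37 | $y^2+y=x^3-x$ | $1,2,3,4,6$ | $-2,-3,-2,-1$ |
| 43 | $y^2+y=x^3+x^2$ | $1,2,3,4,7$ | $-2,-2,-4,0$ |
| 61 | $y^2+3xy+y=x^3+x^2$ | $1,2,3,5$ | $-1,-2,-3,1$ |
| 79 | $y^2-3xy+y=x^3-x^2$ | $1,2,3,6$ | $-1,-1,-3,-1$ |

The identification with $X_0^+(p)$ is determined only up to $[-1]$, and we choose it as convenient.

Let $\varpi>0$ generate the group of real parts of the periods of $\omega_f$ on $E$, and put
$$\operatorname{reg}(u,v)=\varpi^{-1}\int_E\eta(u,v)\wedge\omega_f.$$
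Since $E$ has one cusp, the path from $i\infty$ to $a/\ell$ is a loop on $E$. So (5) reads

$$\operatorname{reg}(\psi,\psi')=\frac{\kappa\pi}6\,\mu\,L'(E,0),\qquad\mu\in\mathbb Z.\tag{12}$$

We use the notation of [RV2]. Extend $[Q]\diamond[Q']=[Q-Q']$ bilinearly, identify $[-Q]$ with $-[Q]$, and write $[n]=[nP]$ and $[c_1,c_2,\dots]=\sum c_n[n]$. By [Bl] and [Be], $\operatorname{reg}(u,v)$ is a linear function of $(u)\diamond(v)$, and it vanishes when $v=1-u$. We write $\approx$ for equality under this linear function. When listing divisors we omit the multiple of $[O]$, which is fixed by the degree. Most of our relations come from pairs of parallel lines, as in [RV2] and [Me].

Let $H_D$ be the divisor on $E$ formed by the $h(D)$ Heegner points of exact discriminant $D$. It is irreducible over $\mathbb Q$, and its points are defined over the ring class field. Distinct $D$ give disjoint divisors. When $h(D)=1$ we write $H_D=[P_D]$. Solving (8) gives the following table, in which the fractions come from the elliptic points.

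| $p$ | case | $(\psi)$ | $(\psi')$ |
|---|---|---|---|
| 37 | I | $H_{-7}+\frac12H_{-4}$ | $H_{-11}+H_{-12}+\frac13H_{-3}$ |
| 43 | I | $H_{-7}+H_{-8}$ | $H_{-20}+\frac13H_{-3}$ |
| 61 | II | $H_{-12}+\frac13H_{-3}$ | $H_{-19}+\frac12H_{-4}$ |
| 79 | III | $H_{-7}-\frac13H_{-3}$ | $H_{-68}+H_{-43}-4H_{-7}$ |

Three facts locate these points. First, each divisor in the table sums to zero in $E(\mathbb Q)\otimes\mathbb Q$.

Second, $x$ and $y$ have $q$-expansions in $\mathbb Z((q))$ with leading coefficient $\pm1$. So they are integral over $\mathbb Z[j]$, and every $P_D$ is an integral point. For the same reason $j(z)+j(pz)\in\mathbb Z[x,y]$.

Third, the Hecke operators at $2$ and $3$ give

$$3P_{-12}=a_2P_{-3},\qquad P_{-28}=(a_2-2)P_{-7},\qquad 3P_{-27}=(a_3-1)P_{-3}.\tag{13}$$

**Conductor 61.** We have $P_{-3}=-3P_{-12}$ and $P_{-4}=-2P_{-19}$. By the list of integral points we may take $P_{-12}=P$, and then $P_{-19}=-P$. Hence $3(\psi)=3[1]+[-3]$ and $2(\psi')=2[-1]+[2]$, and

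$$6\,(\psi)\diamond(\psi')=[-20,8,3,0,-1],\qquad (x)\diamond(y)=[5,-4,1].\tag{14}$$

Here $2P=(-1,2)$ and $3P=(-2,1)$. Let $D_0$ be the pair of points with $y=-x$ and $x^2+3x+1=0$, and let $D_n$ be its translate by $nP$. The sum of $D_0$ is $-P$, so $D_{1-n}$ is identified with $-D_n$. We have
$$\begin{aligned}(x+y)&=[1]+D_0,&(x+y+1)&=[-1]+[-2]+[3],\\ (y)&=2[1]+[-2],&(y-1)&=[3]+D_{-1},\\ (x^2-y)&=3[1]+[-3],&(y+2x+1)&=[-1]+D_1,\end{aligned}$$
and $(x+1)=[2]+[-2]$.

Apply $(u)\diamond(1-u)\approx0$ to $u=-x-y$, to $u=y$, and to $u=(x^2-y)/(x+1)^2$. For the last one, $1-u=(y+2x+1)/(x+1)^2$. We get
$$\begin{aligned}4D_1+D_2-D_4+[-6,-3,4]&\approx0,\\ -D_1-3D_2+2D_3+[-6,1,3,0,-1]&\approx0,\\ -3D_1+2D_2-2D_3+D_4+[-13,-2,9,0,-2]&\approx0.\end{aligned}$$
The sum of these is
$$[-25,-4,16,0,-3]=3\,[-20,8,3,0,-1]+7\,[5,-4,1].$$
So $18\operatorname{reg}(\psi,\psi')=-7\operatorname{reg}(x,y)$, and by (12)

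$$\operatorname{reg}(x,y)=-3\pi\mu\,L'(E_{61},0).\tag{15}$$

**Conductor 79.** We have $P_{-3}=3P_{-7}$, and (13) gives $P_{-27}=-2P_{-7}$. We may therefore take $P_{-7}=P$. Then $P_{-12},P_{-27},P_{-3},P_{-28}$ are $-P,-2P,3P,-3P$, which leaves $2P$ and $\pm6P$ as candidates for $P_{-43}$.

Since $x(6P)=33$, the points $\pm6P$ are congruent modulo $11$ to $P_{-7}$ or $P_{-12}$. But the $j$-invariants of discriminants $-43,-7,-12$ are $6,2,1$ modulo $11$, and $j(z)+j(pz)=2j(z)$ at these points. Hence $P_{-43}=2P$.

Here $2P=(1,2)$, $3P=(-2,-3)$ and $4P=(\frac34,\frac18)$. The function
$$g=\frac{x^2+y}{x+2}$$
has divisor $3[1]-[3]=3(\psi)$, and $g(2P)=1$. Since $\Psi^k$ is constant on $T_{11}$, the values of $g$ on $H_{-68}$ are roots of unity. They lie in the Hilbert class field of $\mathbb Q(\sqrt{-17})$, so they belong to $\{\pm1,\pm i\}$. They are not $\pm1$, because $H_{-68}$ is irreducible of degree $4$ while $g$ has degree $3$.

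Let $R=(\frac12,\frac{1+i}4)$ and $C_n=[nP+R]+[nP-R]$, so that $C_{-n}$ is identified with $-C_n$. Then $C_2$ consists of the points $(1\mp2i,1\pm i)$, where $g=\mp i$. It follows that
$$(1+g^2)=H_{-68}+C_2-2[3].$$
Subtract this from $(\psi')$, and use $(g)\diamond(1+g^2)\approx0$ and $(g)\diamond(g)=0$. This gives

$$3\,(\psi)\diamond(\psi')\approx(g)\diamond\big(2[1]+[2]-C_2-[O]\big)=4C_1-2C_2+[-3,0,1].\tag{16}$$

Let $D_0$ now be the pair with $y=x$ and $x^2+x-1=0$, and let $D_n$ be its translate by $nP$. Again $D_{1-n}$ is identified with $-D_n$. We have
$$\begin{aligned}(y-x+1)&=[-1]+[-2]+[3],\\ (y-x)&=[1]+D_0,&(y-x-1)&=[2]+C_{-1},\\ (y-2x)&=[1]+[2]+[-3],&(y-2x-1)&=[3]+D_{-1},\\ (x+2y-1)&=2[-2]+[4],&(x+2y-3)&=[-4]+C_2,\\ (2y-3x)&=[1]+[3]+[-4],&(2y-3x+2)&=[-1]+[-3]+[4].\end{aligned}$$

We also need $u=x(y-3x+1)/(x-1)$, which has divisor $[1]+3[-1]-[-2]$. It equals $1$ on $D_1$, where $y=2x-1$ and $x^2+x=1$. It also equals $1$ on $D_{-1}$, where $y=2x+1$ and $x^2-x=1$. Each row of the next table is $\approx0$.

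| source | relation | weight |
|---|---|---|
| $y-x,\ y-x+1$ | $4D_1+D_2-D_4+[-6,-3,4]$ | 2 |
| $y-2x,\ y-2x-1$ | $-4D_2+D_3+D_4+[-4,-4,6,0,0,-1]$ | 2 |
| $u,\ 1-u$ | $-8D_1+6D_2-2D_3+[-3,0,1]$ | 1 |
| $y-x+1,\ y-x-1$ | $-4C_1+C_4+[4,6,-4,-1]$ | 4 |
| $x+2y-1,\ x+2y-3$ | $4C_2-2C_4+[0,8,0,-6,0,0,0,1]$ | 2 |
| $2y-3x,\ 2y-3x+2$ | $[-8,1,-8,8,0,1,0,-1]$ | 2 |

Add the rows, with these weights, to four times (16). The result is
$$12\,(\psi)\diamond(\psi')\approx[-35,28,-7]=-7\,(x)\diamond(y).$$
By (12),

$$\operatorname{reg}(x,y)=-2\pi\mu\,L'(E_{79},0).\tag{17}$$

**Conductor 43.** From $P_{-28}=-4P_{-7}$ and $P_{-8}=-P_{-7}$ we get $(\psi)=(x)$. The point $P_{-3}$ is $-3$ times the sum of $H_{-20}$, so we may take $P_{-3}=3P=(1,-2)$. Then $H_{-20}$ lies on a rational line $y=tx$, and its $x$-coordinates are the roots of
$$x^2+(1-t^2)x-t.$$
These roots are irrational. They are also roots of unity, because $\Psi^k$ is constant on $T_3$ and $x(P_{-3})=1$. So their product is $1$, and $t=-1$.

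It follows that $3(\psi')$ is the divisor of
$$v=\frac{(x+y)^3(x-1)}{x^2-y}=(x^2+7x)y+4x^3+8x^2+3x+1.$$
Over $\mathbb Q(x)$ this function has trace $8x^3+15x^2-x+2$ and norm $-(x-1)(x^2+1)^3$. Hence $x$ and
$$y_1=-\frac{v}{(x-1)(x^2+1)}$$
generate $\mathbb Q(E)$ and satisfy the polynomial in (3). The $\diamond$-product of two even divisors is zero, so

$$\operatorname{reg}(x,y_1)=3\operatorname{reg}(\psi,\psi')=\tfrac{25}2\pi\mu\,L'(E_{43},0).\tag{18}$$

**Conductor 37.** The table and (13) give
$$P_{-4}=-2P_{-7},\quad P_{-28}=-4P_{-7},\quad P_{-3}=3P_{-11},\quad P_{-12}=-2P_{-11},\quad P_{-27}=-4P_{-11}.$$
So we may take $P_{-7}=P$ and $P_{-11}=-P$. Then
$$6\,(\psi)\diamond(\psi')=[-31,22,-3,-1]=5\,[1,2,-3,1]+6\,[-6,2,2,-1].$$
By [RV2, (10) and (12)], we have $(x)\diamond(y)=[1,2,-3,1]$ and $[-6,2,2,-1]\approx-5\,(x)\diamond(y)$. Thus $6\operatorname{reg}(\psi,\psi')=-25\operatorname{reg}(x,y)$, and

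$$\operatorname{reg}(x,y)=-\pi\mu\,L'(E_{37},0).\tag{19}$$

## 4. From the regulator to Mahler's measure

Let $\gamma$ generate the part of $H_1(E,\mathbb Z)$ on which complex conjugation acts by $-1$. Suppose that $u,v\in\mathbb R(E)$ satisfy a tempered polynomial and generate the function field. Then $\eta(u,v)$ has no residues, and conjugation changes its sign. Riemann's bilinear relation therefore gives

$$\operatorname{reg}(u,v)=\pm\int_\gamma\eta(u,v).\tag{20}$$

Write any of the polynomials in (1)–(3) as $Q=Q_2y^2+Q_1y+Q_0$. Inspection of its Newton polygon shows that it is tempered, and $m(Q_2)=0$. We claim that
$$|Q_1|>|Q_2|+|Q_0|\qquad\text{for }|x|=1.$$
For (1) and (2), put $t=|x\pm1|$; then $|3x\pm1|^2=4+3t^2>(1+t)^2$. For (3), put $c=\operatorname{Re}x$; then
$$|Q_1|^2=250+110c+88c^2+128c^3.$$
This is increasing in $c$, so $|Q_1|\ge10$, while $|Q_2|+|Q_0|\le8$.

By Rouché's theorem, exactly one point of the curve above each $x$ on the unit circle has $|y|>1$, where $y=\infty$ is allowed. These points form a simple closed curve $\sigma$ on $E$, which conjugation reverses. Jensen's formula gives
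$$2\pi\,m(Q)=-\int_\sigma\eta(x,y).$$

An integer polynomial of measure zero is a product of cyclotomic polynomials in monomials, up to a monomial factor [Sm]. So $m(Q)>0$, and $\sigma$ is not null-homologous. Being simple, its class is primitive, and hence equal to $\pm\gamma$. By (20), $2\pi m(Q)$ is the absolute value of the regulator in (15), (17) or (18).

For $p=37$ we quote [RV2, (19), (24), (25)]. They say that the two measures in (4) are $\frac7{2\pi}$ and $\frac5{2\pi}$ times $|\operatorname{reg}(x,y)|$, and we combine this with (19).

Put $\beta=-L'(E,0)=pL(E,2)/4\pi^2$. We have now shown that each of the measures in (1)–(4) equals $C|\mu|\beta$, where $-C$ is the asserted coefficient and $\mu$ is a nonzero integer. It remains to show that $|\mu|=1$.

By Hasse's bound, the Euler factors of $L(E,2)$ at the primes $q>7$ have product at least
$$\prod_{q>7}(1+q^{-3/2})^{-2}=\left(\frac{\zeta(3)}{\zeta(3/2)}\prod_{q\le7}(1+q^{-3/2})\right)^2>0.727.$$
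The four remaining factors are given by the first table of §3, so we get a lower bound for $\beta$. In the other direction, $m(Q)$ is at most the logarithm of the $L^2$ norm of $Q$. For $p=37$ we take the first polynomial in (4).

| $p$ | $C$ | $\beta$ exceeds | $m(Q)$ is at most |
|---|---|---|---|
| 37 | $7/2$ | $0.27$ | $\frac12\log20<1.50$ |
| 43 | $25/4$ | $0.33$ | $\frac12\log304<2.86$ |
| 61 | $3/2$ | $0.58$ | $\frac12\log13<1.29$ |
| 79 | $1$ | $0.79$ | $\frac12\log13<1.29$ |

In every row $m(Q)<2C\beta$. Therefore $|\mu|=1$, and (1)–(4) follow.

**Remarks.** 1. In cases I and II we can normalize so that $\Psi^k=1$ on $T'$ and $\Psi'^k=1$ on $T$. For prime $N$, the symbol $\{\psi^k,\psi'^k\}$ then has trivial tame symbols away from the cusp, and also at the cusp by Weil reciprocity. So for infinitely many primes $N$, the curve $X_0^+(N)$ carries a single symbol in $K_2$ with regulator given by (5), although it has no nonconstant modular units.

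2. Formula (12) also holds for the other five curves $X_0^+(p)$ of genus one, those with $p=53,83,89,101,131$. It is an explicit elliptic dilogarithm formula, supported on differences of Heegner points, of the kind whose existence is proved in [GL]. For these five curves we have not determined $\mu$ or deduced a formula for a Mahler measure.

3. For $\ell=5$, the curves $T_2$ and $T_3$ are given by the modular equations of degrees $2$ and $3$ for the Rogers–Ramanujan continued fraction. They are the zero loci of Klein's icosahedral invariants of bidegrees $(3,3)$ and $(4,4)$. The proof does not use this description.

## References

[Be] A. Beilinson, Higher regulators and values of $L$-functions, *J. Soviet Math.* 30 (1985).

[Bl] S. Bloch, *Higher regulators, algebraic K-theory, and zeta functions of elliptic curves*, CRM Monograph Series 11, 2000.

[Bo] D. Boyd, Mahler's measure and special values of $L$-functions, *Experiment. Math.* 7 (1998).

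[Br1] F. Brunault, Value at 2 of the $L$-function of an elliptic curve, thesis, arXiv:math/0602186.

[Br2] F. Brunault, Regulators of Siegel units and applications, arXiv:1504.08127.

[Br3] F. Brunault, Parametrizing elliptic curves by modular units, arXiv:1504.00999.

[Cr] J. Cremona, *Algorithms for modular elliptic curves*, 2nd ed., Cambridge, 1997.

[Del] P. Deligne, Théorie de Hodge II, *Publ. Math. IHÉS* 40 (1971).

[De] C. Deninger, Deligne periods of mixed motives, $K$-theory and the entropy of certain $\mathbb Z^n$-actions, *J. Amer. Math. Soc.* 10 (1997).

[GL] A. Goncharov and A. Levin, Zagier's conjecture on $L(E,2)$, *Invent. Math.* 132 (1998).

[GKZ] B. Gross, W. Kohnen and D. Zagier, Heegner points and derivatives of $L$-series II, *Math. Ann.* 278 (1987).

[HZ] F. Hirzebruch and D. Zagier, Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus, *Invent. Math.* 36 (1976).

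[KS] E. Kani and W. Schanz, Modular diagonal quotient surfaces, *Math. Z.* 227 (1998).

[LM] The LMFDB Collaboration, *The L-functions and modular forms database*, elliptic curves 37.a1, 43.a1, 61.a1, 79.a1.

[Me] A. Mellit, Elliptic dilogarithms and parallel lines, *J. Number Theory* 204 (2019).

[RV1] F. Rodriguez-Villegas, Modular Mahler measures I, in *Topics in number theory*, Kluwer, 1999.

[RV2] F. Rodriguez-Villegas, Identities between Mahler measures, arXiv:math/0612670.

[Ro] M. Rogers, Predicting the rational numbers in Beilinson's conjecture for elliptic curves, arXiv:2612.29574.

[RZ] M. Rogers and W. Zudilin, From $L$-series of elliptic curves to Mahler measures, *Compositio Math.* 148 (2012).

[Sm] C. Smyth, A Kronecker-type theorem for complex polynomials in several variables, *Canad. Math. Bull.* 24 (1981).

[Zu] W. Zudilin, Regulator of modular units and Mahler measures, arXiv:1304.3869.
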